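\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem*{coro}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathcal M}
\newcommand{\tM}{\tilde{\mathcal M}}
\newcommand{\G}{\mathcal G}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\parskip=\medskipamount

\begin{document}
\title{Haupt's theorem for affine invariant manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\M$ be an affine invariant manifold in a stratum of abelian differentials. We show that every relative cohomology class of positive area which satisfies the linear equations of $\M$ is the period class of a surface in $\M$, unless its absolute periods form a lattice. The classes which do not occur make up finitely many monodromy orbits of rational subspaces, and there are none if $\M$ is not defined over $\Q$. This is used to show that if $\M$ has rank two and is defined over $\Q$, then none of its eigenform loci for real quadratic fields is empty.
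\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a closed oriented surface of genus $g\geq 1$ and let $\Sigma\subset S$ be a nonempty finite set. Denote by $\tilde{\mathcal H}$ the space of marked abelian differentials on $S$ which vanish to prescribed orders at the points of $\Sigma$ and nowhere else. The \emph{period map}
\[\Per:\tilde{\mathcal H}\to H^1(S,\Sigma;\C)\]
is a local homeomorphism. Write $p$ for the projection to absolute cohomology and $\la\,,\ra$ for the intersection form, pulled back by $p$ where necessary. The \emph{area} of a class $\chi=x+iy$ is $\la x,y\ra$, and its \emph{absolute periods} are its values on $H_1(S;\Z)$.

A theorem of Haupt \cite{Ha20} from 1920 identifies the absolute classes which are represented by an abelian differential on a surface of genus $g\geq 2$. The area has to be positive, and if the absolute periods form a lattice, then the area has to exceed its covolume. Kapovich \cite{K20} found a proof based on Ratner's theorem. For strata, the corresponding problem was solved by Le Fils \cite{LF22} and by Bainbridge, Johnson, Judge and Park \cite{BJJP22}, and for relative periods by Le Fils \cite{LF25}.

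By the work of Eskin, Mirzakhani and Mohammadi \cite{EM18,EMM15}, the closure of any $\GL^+(2,\R)$-orbit in a stratum is an \emph{affine invariant manifold} $\M$. Such a manifold lifts to a connected component $\tM$ of $\Per^{-1}(T\otimes\C)$, where $T$ is a linear subspace of $H^1(S,\Sigma;\R)$. The stabilizer $\G$ of $\tM$ in the group of mapping classes fixing $\Sigma$ pointwise is the \emph{monodromy group} of $\M$. Put
\[V=p(T),\qquad K=T\cap\ker p.\]
The space $V$ is symplectic, of dimension twice the \emph{rank} $r$ of $\M$, and $T$ has a \emph{field of definition} $k$ which is a totally real number field.

Symbolic models for the Teichm\"uller flow on a stratum, such as the coding by train tracks of Hamenst\"adt \cite{H11}, start from an explicit supply of period vectors which are known to belong to surfaces. It is pointed out in \cite{H11} that the method does not reach affine invariant manifolds. Indeed, for such a manifold one is only given a system of linear equations, with no indication which of its solutions occur. Our goal is to answer this question. Call a class \emph{realized} if it is contained in $\Per(\tM)$.

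\begin{theo}\label{haupt}
Let $\M$ be an affine invariant manifold.
\begin{enumerate}
\item Every class in $T\otimes\C$ of positive area whose absolute periods do not form a lattice in $\C$ is realized.
\item There are finitely many subspaces $T_1,\dots,T_m$ of $T$, defined over $\Q$ and with $\dim p(T_j)=2$, with the following property. A class in $T\otimes \C$ of positive area fails to be realized if and only if it lies in $\psi T_j\otimes\C$ for some $j$ and some $\psi\in\G$. If $k\neq\Q$ then $m=0$.
\end{enumerate}
\end{theo}

Haupt's obstruction shows that the subspaces $T_j$ cannot be dispensed with. We do not determine them for a general $\M$. For strata, the theorem applies to each connected component of $\tilde{\mathcal H}$ separately.

Eskin, Filip and Wright \cite{EFW18} showed that a manifold of rank two with $k=\Q$ contains a dense union of eigenform loci. For a given real multiplication, the eigenform locus is a finite and possibly empty union of affine invariant manifolds of rank one (Lemma 6.2 of \cite{EFW18}). The eigenplanes of a real quadratic field are symplectic and irrational, so the first part of Theorem \ref{haupt} rules out the empty case.

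\begin{coro}
Suppose that $r=2$ and $k=\Q$. For every self-adjoint action of a real quadratic field on the rational points of $V$ and each of its two eigenplanes $\Pi$, there is a surface in $\tM$ whose absolute period class lies in $\Pi\otimes\C$.
\end{coro}

As in \cite{K20}, the proof of Theorem \ref{haupt} uses homogeneous dynamics, and for this we need to know that the monodromy is large. Let $\hat\Gamma$ and $\Gamma$ be the images of $\G$ in $\GL(T)$ and $\Sp(V)$, and let $\mathcal O$ be the ring of integers of $k$. A subscript $k$ denotes $k$-rational points. The group $\hat \Gamma$ acts trivially on $K$. Hence $\psi\mapsto\psi-1$ identifies the kernel of $\hat\Gamma\to\Gamma$ with a subgroup of $\Hom_k(V_k,K_k)$, the group of \emph{translations}.

\begin{theo}\label{monodromy}
If $r\geq2$, then $\Gamma$ has finite index in $\Sp(V\cap H^1(S;\mathcal O))$. For every $r\geq 1$, the translations span $\Hom_k(V_k,K_k)$ over $\Q$.
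\end{theo}

Zariski density of these groups is known, see \cite{H14,EFW18}. For strata, finite index is contained in the work of Avila, Matheus and Yoccoz \cite{AMY18} and of Guti\'errez-Romo \cite{G19} on Rauzy--Veech groups. Deducing finite index from the presence of enough unipotent elements is a standard strategy, see for instance \cite{SV14}. The difficulty here is to find such elements in a manifold about which nothing explicit is known.

\paragraph{\bf Organization of the article and outline of the proofs}
Section \ref{sec:prelim} contains the facts on affine invariant manifolds which we use, and three lemmas about cylinders.

In Section \ref{sec:line} we realize every class $x+iy$ of positive area which satisfies no integral relation beyond those of $T$. We deform a surface so that its real part moves along the line $x+sy$, and we apply the Teichm\"uller flow. On each component of a limit surface, the deformation turns into a horocycle flow. Nondivergence of horocycles is then used to show that some limit is not degenerate, and near such a limit the class is realized.

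Section \ref{sec:mon} is devoted to Theorem \ref{monodromy}. We start with a surface which is covered by a single class of parallel cylinders. The lengths of its horizontal saddle connections range over a polytope. Suitable edges of this polytope yield unipotent elements of $\Gamma$ which are not transvections, with parameters in a subfield of $k$. Different edges are combined to obtain all of $k$.

In Section \ref{sec:image}, the theorems of Ratner and of Mozes and Shah reduce Theorem \ref{haupt} to finitely many subspaces, which are rational or quadratic. The quadratic ones are excluded with the result of Section \ref{sec:line}.

\section{Affine invariant manifolds and cylinders}\label{sec:prelim}

This section fixes notation and prepares the geometric tools for the rest of the article.

\subsection{Periods and monodromy}
We write $(x,y)$ for a surface in $\tM$ with period class $x+iy$ whenever it is obtained from a given surface by an evident path. A path in $\tilde{\mathcal H}$ which starts in $\tM$ and has periods in $T\otimes\C$ stays in $\tM$. The map $\tM/\G\to\M$ is proper. The set of realized classes is open and invariant under $\hat\Gamma$ and $\GL^+(2,\R)$. The Teichm\"uller flow and the horocycle flow are
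\[\Phi^t(x,y)=(e^tx,e^{-t}y),\qquad h_u(x,y)=(x+uy,y).\]

The following facts are used throughout. The space $V$ is symplectic \cite{AEM17}. The manifold $\M$ is an algebraic variety, and $k$ is totally real \cite{F16}. By Theorems 1.5 and 5.1 of \cite{W14}, the representation of $\Gamma$ on $V$ is absolutely irreducible with trace field $k$, the Galois conjugates of $V$ form a direct sum, and every proper $\hat\Gamma$-invariant subspace of $T$ is contained in $K$.

\subsection{Cylinders}
Horizontal curves are oriented to the right. For the core curve $\gamma$ of a horizontal cylinder, let $\gamma^*\in H^1(S,\Sigma;\Z)$ be the class which counts upward crossings of $\gamma$. Thus $\la\xi,\gamma^*\ra=\xi(\gamma)$, and $\gamma^*$ vanishes on horizontal saddle connections. A \emph{class} of cylinders on a surface in $\tM$ is a maximal family of cylinders whose core curves define proportional functionals on $T$.

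Let $E$ be a horizontal class with core curves $\gamma_i$ and heights $h_i$. Write $\xi(\gamma_i)=c_i\,\xi(\gamma_1)$ for $\xi\in T$. The numbers $c_i$ are positive and lie in $k$. Wright's cylinder deformation theorem \cite{W15} states that $y_E=\sum_ih_i\gamma_i^*\in T$. Moreover, the space of all $(t_i)$ with $\sum_it_ic_i\gamma_i^*\in T$ is rational (see Corollary 3.4 of \cite{W15}).

A \emph{twist vector} of $E$ is a nonzero vector $\sigma=\sum_in_ic_i\gamma_i^*\in T$ with integers $n_i\geq0$. The twist vectors span a finitely generated cone which contains $y_E$, and there are twist vectors with all $n_i>0$. Shearing in the direction $\sigma$ shows that the Dehn multitwist with exponents $n_i$ belongs to $\G$. Up to inversion it acts on $T$ as $1+N_\sigma$, where
\begin{equation}\label{twist}
N_\sigma\xi=\sum_in_i\,\xi(\gamma_i)\gamma_i^*=\xi(\gamma_1)\sigma=\alpha\la\xi,\sigma\ra\sigma\qquad(0<\alpha\in k).
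\end{equation}

We also use the theorem of Smillie and Weiss \cite{SW04} that the closure of every horocycle orbit contains a horizontally periodic surface. The first lemma is an instance of the cylinder collapses used in \cite{AW23}.

\begin{lemma}\label{oneclass}
There is a horizontally periodic surface in $\tM$ whose horizontal cylinders form a single class.
\end{lemma}
\begin{proof}
Take a horizontally periodic surface and a horizontal class $D$ on it. After a small change of the real part within $T$, there is no vertical saddle connection, and the vertical flow is minimal. Its first return map to the core curves of $D$ presents the surface as a union of zippered rectangles. Decrease the heights of all other classes linearly to zero. The periods stay in $T\otimes\C$ and the widths of the rectangles do not change. The height of each rectangle, and the distances from a singular point on its side to its top and bottom, stay bounded from below. Hence the path converges in $\tM$, and the limit is covered by $D$.
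\end{proof}

\begin{lemma}\label{approx}
Let $G$ be a set of horizontal saddle connections on $q\in\tM$ and let $\epsilon>0$. There is a horizontally periodic surface $q'\in\tM$ with the following properties.
\begin{enumerate}
\item All twist vectors of the horizontal classes of $q'$ vanish on $G$.
\item The horizontal core curves of $q'$ are core curves of cylinders on $q$. These cylinders have slope less than $\epsilon$ in absolute value, and they cover $q$ up to a set of area less than $\epsilon$.
\end{enumerate}
\end{lemma}
\begin{proof}
There are $u_n\in\R$ and $\psi_n\in\G$ such that $\psi_nh_{u_n}q$ converges to a horizontally periodic surface $q_\infty$. After passing to a subsequence, each member of $\psi_nG$ converges to a union of horizontal saddle connections of $q_\infty$ and is homologous to this union. The horizontal cylinders of $q_\infty$ persist for large $n$, and their total area converges to the area of $q$. The vertical components of their holonomies tend to zero, and these components are the same on $q$ as on $h_{u_n}q$. As the lengths of cylinders on $q$ are bounded from below, their slopes on $q$ tend to zero. Put $q'=\psi_n^{-1}q_\infty$ for a large $n$.
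\end{proof}

Call a multicurve in $S-\Sigma$ \emph{pinchable} if its hyperbolic length tends to zero along some sequence in $\tM$.

\begin{lemma}\label{finite}
There are only finitely many $\G$-orbits of pinchable multicurves.
\end{lemma}
\begin{proof}
Take the closure of the projectivization of $\M$ in the projectivized Hodge bundle over the Deligne--Mumford compactification, and normalize it. The result is a compact normal variety which contains the projectivization $X$ of $\tM/\G$ as a Zariski open subset. Each of its points $z$ has a neighborhood $O$ such that $O\cap X$ is connected, and such that for some $\epsilon_O>0$, the curves of length at most $\epsilon_O$ on a surface in $O\cap X$ are precisely those which are pinched at $z$. By connectedness, these curves define a single $\G$-orbit of multicurves. Finitely many of the sets $O$ form a cover. Every pinchable multicurve is contained in a multicurve from one of the corresponding orbits.
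\end{proof}

\section{Classes without additional relations}\label{sec:line}

The goal of this section is the following special case of Theorem \ref{haupt}.

\begin{proposition}\label{generic}
Let $\chi=x+iy\in T\otimes\C$ have positive area. Assume that every class in $H_1(S,\Sigma;\Z)$ which is annihilated by $\chi$ is annihilated by $T$. Then $\chi$ is realized.
\end{proposition}

The idea of viewing a line of measured foliations as a horocycle goes back to Minsky and Weiss \cite{MW14}, who do so under a positivity assumption on the invariant measures. The work below consists in finding a point on our line where no such assumption has to be made.

\subsection{Limits along a line}
The real parts of surfaces in $\tM$ form an open symmetric cone in $T$. Adjusting the heights of the surface in Lemma \ref{oneclass} and rotating it shows that this cone contains a twist vector $\sigma$. By irreducibility we may replace $\chi$ by a translate under $\hat\Gamma$ with $\la x,\sigma\ra\neq0$. Then $(1+N_\sigma)^nx/n$ converges to a nonzero multiple of $\sigma$. Thus we may assume that there is a surface $(x,y_0)\in\tM$.

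Let $\omega$ be its differential, and let $\beta$ be a smooth closed one-form which represents $y$ and vanishes near $\Sigma$. For small $|s|$, the forms $\operatorname{Re}\omega+s\beta$ and $\operatorname{Im}\omega$ define a surface
\[q_s=(x+sy,y_0)\in\tM.\]
A saddle connection is not annihilated by $T$. So by the hypothesis on $\chi$, only countably many $q_s$ have a vertical saddle connection. We call these parameters \emph{exceptional}.

Let $\phi_s$ be the value of $\beta$ on the upward unit vector field of $q_s$. These functions are uniformly bounded, and $\int_{q_s}\phi_s=\la x,y\ra>0$. Let $A_R\phi_s$ be the average of $\phi_s$ along the vertical flow over time $R$, and let $\bar\phi_s$ be its limit in $L^2$ as $R\to\infty$. For fixed $R$, the function $A_R\phi_s$ depends continuously on $s$ in $L^2$. Hence $\|\bar\phi_s\|=\inf_R\|A_R\phi_s\|$ is upper semicontinuous. By Baire's theorem it has a point of continuity $s_0$ which is not exceptional.

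We have $\|A_R\phi_s-\bar\phi_s\|^2=\|A_R\phi_s\|^2-\|\bar\phi_s\|^2$ and $\|A_R\phi_s\|\leq\|A_{R_0}\phi_s\|+O(R_0/R)$. Therefore
\begin{equation}\label{ergodic}
\|A_R\phi_s-\bar\phi_s\|\to0\quad\text{and}\quad\|\bar\phi_s-\bar\phi_{s_0}\|\to0\qquad(s\to s_0,\ R\to\infty).
\end{equation}
A minimal translation flow has finitely many ergodic measures, so $\bar\phi_{s_0}$ takes its values in a finite set $\Theta$.

In flat coordinates $(\mathsf x,\mathsf y)$ of $\Phi^tq_s$ we have
\begin{equation}\label{form}
e^{-t}\beta=O(e^{-2t})\,d\mathsf x+\phi_s\,d\mathsf y.
\end{equation}
Passing from $\Phi^tq_s$ to $\Phi^tq_{s+ue^{-2t}}$ adds $ue^{-t}\beta$ to $d\mathsf x$. So for $|u|\leq2$ and large $t$, the identity is a uniformly bi-Lipschitz map between these two surfaces.

Let $s_n\to s_0$ and $t_n\to\infty$. The surfaces $\Phi^{t_n}q_{s_n}$ have bounded area, so a subsequence converges in the Hodge bundle over the Deligne--Mumford compactification to a differential without poles. A \emph{piece} is a component $Y$ of such a limit on which the differential is not zero. It is a closed translation surface, with the nodes and the points of $\Sigma$ on it as marked points.

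Compact subsets of the complement $Y^\circ$ of the marked points embed in $\Phi^{t_n}q_{s_n}$ by maps which converge to local translations. Away from the pieces, the injectivity radius tends to zero (see \cite{MW17} and Section 2 of \cite{CW21}). The complement of small discs about the marked points of $Y$ defines an incompressible subsurface $U_n\subset S-\Sigma$, which we call the \emph{type} of $Y$.

\begin{lemma}\label{piece}
For each piece $Y$ there is a number $\theta=\theta(Y)\in\Theta$ with the following properties.
\begin{enumerate}
\item On $Y$, the functions $\phi_{s_n}$ converge weakly to $\theta$, and suitably normalized local primitives of $e^{-t_n}\beta$ converge uniformly to $\theta\,\mathsf y$.
\item If $u_n\to u\in[-2,2]$ and $\tau\geq0$, then $\Phi^\tau h_{\theta u}Y$ is a piece of the sequence $\Phi^{t_n+\tau}q_{s_n+u_ne^{-2t_n}}$, with the same type and the same number $\theta$.
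\end{enumerate}
Moreover, there is a piece with $\theta(Y)>0$.
\end{lemma}
\begin{proof}
Pass to a subsequence along which $\phi_{s_n}$ has a weak limit $\phi$ on $Y$. By (\ref{form}), the form $\phi\,d\mathsf y$ is closed, so $\phi$ is constant in the horizontal direction. If $R_n\to\infty$ and $R_n=o(e^{t_n})$, then $A_{R_n}\phi_{s_n}$ has the same weak limit, and by (\ref{ergodic}) so does $\bar\phi_{s_n}$. Hence $\phi$ is constant in the vertical direction as well. As $Y^\circ$ is connected, $\phi$ is a constant $\theta$.

The primitives of $e^{-t_n}\beta$ are uniformly Lipschitz, and (1) follows. In particular, for small $a>0$ the averages $A_{ae^{t_n}}\phi_{s_n}$ converge uniformly to $\theta$ on a small square in $Y$. By (\ref{ergodic}) this implies $\theta\in\Theta$. Statement (2) holds since the flat coordinates of the deformed surfaces converge to $(\mathsf x+u\theta\mathsf y,\mathsf y)$, and the deformation is uniformly bi-Lipschitz.

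For the last statement, take horizontal segments in $q_{s_0}$ which shrink to a regular point. The first return map to each of them decomposes $q_{s_0}$ into a bounded number of rectangles whose heights tend to infinity. On one of the rectangles, the integral of $\phi_{s_0}$, and hence the area, is bounded from below by a positive constant. Choose $t_n$ so that $\Phi^{t_n}$ makes this rectangle a square. The squares converge into a piece, and this piece has $\theta>0$.
\end{proof}

\subsection{A limit which does not degenerate}
The \emph{complexity} of a piece $Y$ is the number of curves in a pants decomposition of $Y^\circ$. Fix a number $\theta>0$ which is attained by some piece. Among all pieces of all sequences with $\theta(Y)=\theta$, choose one of maximal complexity. Let $Y$ denote this piece, $(s_n,t_n)$ its sequence, $U_n$ its type and $a$ its area.

\begin{lemma}\label{whole}
The complexity of $Y$ equals the complexity of $S-\Sigma$.
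\end{lemma}
\begin{proof}
By the nondivergence theorem of Minsky and Weiss (Theorem 6.3 of \cite{MW02}), there is a compact set $\mathcal K$ of translation surfaces with the following property. For every surface $Z$ of area $a$ and of complexity at most that of $S-\Sigma$, and for all sufficiently large $\tau$, we have $\Phi^\tau h_{\theta u}Z\in\mathcal K$ for at least half of all $u\in[0,1]$.

For $Z\in\mathcal K$, let $Z_\epsilon$ be the complement of the $\epsilon$-discs about the marked points, where $\epsilon$ is small and fixed. Let $d>0$ be smaller than the distance from $\theta$ to the other points of $\Theta$. Call a pair $(s,t)$ \emph{$n$-good} if for some $Z\in\mathcal K$ there is a $2$-bi-Lipschitz embedding of $Z_\epsilon$ into $\Phi^tq_s-\Sigma$ whose image is isotopic to $U_n$, and if the mean of $\phi_s$ over this image is within $d/2$ of $\theta$.

We claim that the following holds for all large $n$. Let $(s,t)$ either be equal to $(s_n,t_n)$, or be $n$-good with $t\geq t_n$ and $|s-s_n|\leq2e^{-2t_n}$. Then for every $b\in\R$ there is an $n$-good pair $(s',t')$ with
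\begin{equation}\label{step}
t'\geq t+1,\qquad|s'-s|\leq e^{-2t},\qquad|s'-b|>2e^{-2t'}.
\end{equation}

Otherwise there is a sequence of counterexamples $(s,t,b)$ with $n\to\infty$. Along a subsequence, either they all have $(s,t)=(s_n,t_n)$, in which case we put $Y'=Y$, or the embedded copies of $Z_\epsilon$ converge into a piece $Y'$. In the second case, the condition on the mean gives $\theta(Y')=\theta$. The type of $Y'$ contains $U_n$. If some boundary curve of $U_n$ were not peripheral in it, then $Y'$ would have larger complexity than $Y$. So $Y'$ has type $U_n$.

Next we check that $Y'$ has area $a$. Represent $U_n$ on $q_s$ by the subsurface with geodesic boundary which contains no flat cylinder parallel to its boundary, as in \cite{R05}. Its area is not changed by the Teichm\"uller flow. Along a sequence with a piece of type $U_n$, this area converges to the area of the piece, because the annulus between a small circle about a marked point and the geodesic boundary has small area. The surfaces $\Phi^tq_s$ have the piece $Y'$. By Lemma \ref{piece}, a subsequence of the surfaces $\Phi^{t_n}q_s$ has a piece $h_{\theta u}Y$ of the same type. So the two areas agree.

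We may assume that $(b-s)e^{2t}$ converges to some $u_b\in[-\infty,\infty]$. For large $\tau$ there is some $u\in[0,1]$ with $|u-u_b|>3e^{-2\tau}$ and $\Phi^\tau h_{\theta u}Y'\in\mathcal K$. By Lemma \ref{piece}, the pair $(s+ue^{-2t},t+\tau)$ is $n$-good for large $n$, and it satisfies (\ref{step}). This proves the claim.

Fix a large $n$ and enumerate the exceptional parameters as $b_1,b_2,\dots$. Starting from $(s_n,t_n)$, apply the claim repeatedly, with $b=b_j$ in step $j$. We obtain $n$-good pairs $(s^j,t^j)$ with $t^j\to\infty$. The numbers $s^j$ converge to some $s^*$ with $|s^*-s^j|\leq2e^{-2t^j}$, so $s^*$ is not exceptional. The surfaces $\Phi^{t^j}q_{s^*}$ are uniformly bi-Lipschitz to the surfaces $\Phi^{t^j}q_{s^j}$, and hence the boundary curves of $U_n$ have bounded length on them. Thus the geodesic representatives of these curves on $q_{s^*}$ have no horizontal component. As $q_{s^*}$ has no vertical saddle connection, all of them are peripheral. This is the assertion of the lemma.
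\end{proof}

\begin{proof}[Proof of Proposition \ref{generic}]
By Lemma \ref{whole}, after a change of marking the surfaces $\Phi^{t_n}q_{s_n}$ converge in $\tilde{\mathcal H}$ to $Y$. By Lemma \ref{piece}, in a period chart about $Y$ the difference between $e^{-t_n}y/\theta$ and the imaginary part $e^{-t_n}y_0$ tends to zero. So for large $n$ we can move along a straight segment from $\Phi^{t_n}q_{s_n}$ to a surface $(e^{t_n}(x+s_ny),e^{-t_n}y/\theta)$ in $\tM$. Its period class lies in the $\GL^+(2,\R)$-orbit of $\chi$.
\end{proof}

\section{The monodromy group}\label{sec:mon}

In this section we prove Theorem \ref{monodromy}. Let $\mathcal N$ be the set of nilpotent endomorphisms $X$ of $T_k$ with $\exp(nX)\in\hat\Gamma$ for some $n\geq1$. It is invariant under conjugation by $\hat\Gamma$. By the Malcev correspondence, its intersection with any Lie algebra of nilpotent endomorphisms is a Lie algebra over $\Q$. We define $\mathcal N_V$ in the same way for $\Gamma$. By (\ref{twist}), $\mathcal N$ contains all the operators $N_\sigma$.

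Fix a surface $(x_1,y)$ as in Lemma \ref{oneclass}. Let $D$ be its horizontal class, with core curves $\gamma_i$ and ratios $c_i$. Consider the polyhedral cone
\[P=\{x\in T\mid x(s)\geq0\text{ for every horizontal saddle connection }s\}.\]
For every interior point $x$ of $P$, there is a surface $(x,y)\in\tM$ with the same horizontal cylinders.

\subsection{Unipotent elements from faces}\label{sec:faces}
Let $T'$ be the span of a face of $P$ on which $x(\gamma_1)$ does not vanish identically, and assume that
\[\dim p(T')\leq3.\]
The face is allowed to be $P$ itself. Let $G$ be the set of horizontal saddle connections annihilated by $T'$. Then $T'$ is the annihilator of $G$ in $T$, and it contains $y$. Choose $x_0$ in the relative interior of the face with $x_0(\gamma_1)=x_1(\gamma_1)$, and such that an integral homology class annihilated by $x_0$ is annihilated by $T'$. Let $K'$ be the radical of $\la\,,\ra$ on $T'$. As $\la x_0,y\ra>0$, it has codimension two. Put
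\[L=\R y+K'.\]
This is an isotropic subspace, and it is the orthogonal complement in $T'$ of any vector in $L-K'$. The goal of this subsection is the following result.

\begin{proposition}\label{unipotent}
Let $K_0\subset K'\cap K$ be a hyperplane of $K'$ which is defined over $k$. Then there is a rational linear combination $X\in\mathcal N$ of operators $N_\sigma$ with $\sigma\in L$ such that $X(T')\subset K'$ and $X(T')\not\subset K_0$.
\end{proposition}

Put $x_\delta=(1-\delta)x_0+\delta x_1$. As $\delta\to0$, the surfaces $(x_\delta,y)$ converge to a translation surface $Y$, possibly disconnected, which is obtained by contracting $G$ and separating the nodes. Let $\Sigma_Y$ be its set of marked points. Then $T'\subset H^1(S,G\cup\Sigma)=H^1(Y,\Sigma_Y)$. Since $y\in T'$, the choice of $x_0$ implies that $Y$ has no vertical saddle connection. Let $\partial$ be the oriented boundary of a regular neighborhood of $G$.

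\begin{lemma}\label{rel}
$K'$ is the kernel of the map $T'\to H^1(Y)$.
\end{lemma}
\begin{proof}
This is clear if $G=\emptyset$. Otherwise, for this proof, perturb $x_1$ so that the surfaces $(x_\delta,y)$ avoid the self-crossings of $\M$ for a sequence of $\delta$. By Theorem 1.2 of \cite{CW21}, which extends the main result of \cite{MW17}, $T'$ is the tangent space of an invariant subvariety through $Y$. This subvariety is a product of prime ones. By Theorem 1.3 of \cite{CW21}, in a prime subvariety the absolute periods of one component determine those of all others, and that component ranges over a dense subset of an affine invariant manifold. Hence the image of $T'$ in $H^1(Y)$ has even dimension. It is a quotient of $p(T')$, so its dimension is at most two. The form $\la\,,\ra$ on $T'$ is pulled back from $H^1(Y)$, and the lemma follows.
\end{proof}

\begin{lemma}\label{relflow}
Let $\eta\in K'$ and $t_1>0$. For all small $\delta>0$ there is a path $q_{\delta,t}=(x_\delta,y+t\eta)$, $0\leq t\leq t_1$, in $\tM$ which starts at $(x_\delta,y)$. If $E$ is a horizontal class on $q_{\delta,t}$, then the following holds.
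\begin{enumerate}
\item Every twist vector $\sigma$ of $E$ satisfies $\sigma\in L$ and $\la x_0,\sigma\ra>0$.
\item The union of $\partial$ with the core curves of $E$ is pinchable.
\item The surface $q_{\delta,t}$ is horizontally periodic.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma \ref{rel}, $\eta$ is the coboundary of a function $c$ on $\Sigma_Y$. Choose $H>4t_1\max|c|$ and divide vertical lengths by $H$. As $Y$ has no vertical saddle connection, we can then stretch horizontally until all saddle connections of $Y$ are longer than $10$. Measure distances on $(x_\delta,y)$ in the same rescaled metric. For small $\delta$, the points at distance in $(0,1]$ from $G\cup\Sigma$ form disjoint annuli, one for each $b\in\Sigma_Y$.

Define a function $f$ which vanishes outside these annuli as follows. On the annulus of $b$, it is $c(b)$ times a cutoff function of the distance, with slope at most $4$, which equals $1$ up to distance $1/4$ and $0$ beyond distance $3/4$. The closed form $df$ vanishes near $G\cup\Sigma$ and represents $\eta$. In the original flat coordinates we have $|\partial f/\partial\mathsf y|<1/t_1$. Thus the forms $d\mathsf x$ and $d\mathsf y+t\,df$ define the required path. Along this path, a neighborhood of $G\cup\Sigma$ of a size independent of $\delta$ is unchanged.

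For fixed $t$, the imaginary part of $q_{\delta,t}$ does not depend on $\delta$, so the class $E$ persists with the same heights as $\delta\to0$. No boundary component of a cylinder of $E$ is contained in $G$, since otherwise the same would be true on $(x_\delta,y)$. The horizontal saddle connections outside $G$ leave the unchanged neighborhood. So the circumferences of $E$ stay bounded from below as $\delta\to0$, and $\la x_0,\sigma\ra>0$. The vector $\sigma$ vanishes on $G$ and is orthogonal to $y+t\eta$, so $\sigma\in L$. This shows (1). For (2), first stretch vertically so that the cylinders of $E$ have large modulus, and then let $\delta\to0$.

For (3), apply Lemma \ref{approx} to the union of $G$ with the boundary of $E$. The resulting twist vectors lie in $T'$ and are orthogonal to those of $E$, so they lie in $L$. Hence $y+t\eta$ vanishes on the corresponding core curves. Therefore horizontal cylinders cover $q_{\delta,t}$ up to an arbitrarily small area.
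\end{proof}

\begin{proof}[Proof of Proposition \ref{unipotent}]
Choose a $k$-rational vector $\eta\in K'-K_0$. Every $\sigma\in L$ with $\la x_0,\sigma\ra>0$ is congruent modulo $K_0$ to a positive multiple of $y+t\eta$ for a unique $t$, which we call the \emph{slope} of $\sigma$. Let $\mathcal E$ be the set of all horizontal classes on the surfaces $q_{\delta,t}$, for all choices of $t_1$.

The set of $t$ for which $q_{\delta,t}$ has a horizontal cylinder is open, because $\eta$ vanishes on the core curve by part (1) of Lemma \ref{relflow}. For $t$ in this set, $y+t\eta$ is a positive combination of twist vectors by part (3). In particular, the twist vectors of classes in $\mathcal E$ have at least two different slopes.

Let $\G'\subset\G$ be the group of mapping classes which fix each oriented component of $\partial$ and preserve $L$. This group preserves $T'$ and fixes each point of $\Sigma_Y$. By Lemma \ref{rel} it acts trivially on $K'$, and so it acts on the plane $L/K_0$. The common kernel in $T'$ of the core curves of any class in $\mathcal E$ equals $L$. Hence by Lemma \ref{finite} and part (2) of Lemma \ref{relflow}, the set $\mathcal E$ meets only finitely many $\G'$-orbits.

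We claim that $\G'$ acts nontrivially on $L/K_0$. Assume otherwise. Then the slopes of all twist vectors of classes in $\mathcal E$ are bounded. Moreover, as $K_0\subset K$, the core curves of these classes define only finitely many functionals on $T$. Choose $t_1$ larger than all the slopes, and fix a small $\delta$. The horizontal cylinders along the path $q_{\delta,t}$ have bounded circumference. So the set of $t\in[0,t_1]$ for which $q_{\delta,t}$ is horizontally periodic is closed as well as open, and it contains $t_1$. But then $y+t_1\eta$ is a positive combination of vectors of smaller slope, which is impossible.

Let $\psi\in\G'$ act nontrivially on $L/K_0$. It fixes $\eta$, so it preserves at most one other line. Hence there is a twist vector $\sigma\in L-K'$ with
\[\psi\sigma\equiv\lambda\sigma+\mu\eta\pmod{K_0},\qquad\lambda,\mu\in k-\{0\}.\]
Let $m(z)=\sum_jm_jz^j$ be the minimal polynomial of $\lambda^2$ over $\Q$, and put
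\[X=\sum_jm_j\,\psi^jN_\sigma\psi^{-j}=\sum_jm_jN_{\psi^j\sigma}.\]
As $L$ is isotropic, all products of these summands vanish, and so $X\in\mathcal N$. For $\xi\in T'$, formula (\ref{twist}) gives
\[X\xi\equiv\alpha\la\xi,\sigma\ra\bigl(m(\lambda^2)\,\sigma+\kappa\mu\,\eta\bigr)\pmod{K_0},\]
where $\kappa=(m(\lambda^2)-m(\lambda))/(\lambda-1)$ if $\lambda\neq1$, and $\kappa=1$ if $\lambda=1$.

It remains to see that $m(\lambda)\neq0$ for $\lambda\neq1$. If $\lambda$ is conjugate to $\lambda^2$, then the finite set of absolute values of its conjugates is invariant under squaring. Hence $|\lambda|=1$. As $\lambda$ is real and $-1$ is not conjugate to $1$, we get $\lambda=1$.
\end{proof}

\subsection{The field of definition}
For the remainder of this section, except in the proof of Theorem \ref{monodromy}, assume that $r\geq2$. Let $\sigma_D=\sum_in_ic_i\gamma_i^*$ be a twist vector with all $n_i>0$, and put $v=p(\sigma_D)$.

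Let $T_0$ be the space of vectors in $T$ which vanish on all horizontal saddle connections. These vectors are combinations of the $\gamma_i^*$, so $p(T_0)=\R v$. The slice of $P/T_0$ given by $x(\gamma_1)=1$ is a compact polytope $\Delta$, and its tangent space projects onto the symplectic space $v^\perp/v$. Call an edge of $\Delta$ \emph{essential} if its direction has nonzero image in $v^\perp/v$. At each vertex, the directions of the essential edges span $v^\perp/v$.

An essential edge $e$ defines a face of $P$ to which Section \ref{sec:faces} applies. The space $W=p(T')$ has dimension three. Its radical is spanned by a $k$-rational vector $w_e$ which is congruent modulo $v$ to a direction of $e$.

\begin{lemma}\label{transverse}
Let $e$ be an essential edge, and let $s\notin G$ be a horizontal saddle connection, adjacent to the cylinders with core curves $\gamma_i$ and $\gamma_{i'}$. There is a twist vector $\sigma\in T'$ such that $N_{\sigma_D}N_\sigma\sigma_D=-\tau\sigma_D$, where $\tau>0$ and $c_i/c_{i'}\in\Q(\tau)$.
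\end{lemma}
\begin{proof}
Triangulate the cylinders of $D$ by horizontal saddle connections and cross saddle connections, and consider the class
\[(x_\delta,\ y+\epsilon(x_\delta-x_0)).\]
The triangle with horizontal side $s'$ and upward side $s''$ has twice the area
\[x_\delta(s')\bigl(y(s'')-\epsilon x_0(s'')\bigr)+\epsilon\,x_\delta(s'')\,x_0(s').\]
This is positive if $\epsilon>0$ is small and $\delta$ is small. We obtain a surface $q\in\tM$ on which the cylinders of $D$ are still horizontal and the members of $G$ have slope $\epsilon$. For fixed $\epsilon$, it converges to $Y$ as $\delta\to0$.

Hence for small $\delta$ there is an open set near the midpoint of $s$ such that every straight line through it with slope close to $\epsilon$ enters both cylinders adjacent to $s$. Apply Lemma \ref{approx} to $q$ and $G$, in the direction of slope $\epsilon$. We find a class with core curves $\gamma_j'$, not horizontal on $q$, one of which crosses both $\gamma_i$ and $\gamma_{i'}$. Let $\sigma\in T'$ be a twist vector of this class whose exponents $n_j'$ are all positive.

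All intersections of the curves $\gamma_l$ with the curves $\gamma_j'$ have the same sign. Let $I_{lj}\geq0$ be the intersection numbers, and put $B_{ll'}=\sum_jI_{lj}n_j'I_{l'j}n_{l'}$. By (\ref{twist}), the vector $c=(c_l)$ satisfies $Bc=\tau c$, with $\tau$ as in the lemma. Let $\rho$ be an embedding of $k$ which fixes $\tau$. Then $B\rho(c)=\tau\rho(c)$, so the numbers $z_l=\rho(c_l)/c_l$ satisfy
\[z_l=\sum_{l'}\frac{B_{ll'}c_{l'}}{\tau c_l}\,z_{l'}.\]
The coefficients form a stochastic matrix with symmetric support. By the maximum principle, $z_l=z_{l'}$ whenever $B_{ll'}>0$. As $B_{ii'}>0$, the embedding $\rho$ fixes $c_i/c_{i'}$. The lemma follows.
\end{proof}

For $a,b\in V_k$ define $a\cdot b\in\mathfrak{sp}(V_k)$ by $(a\cdot b)\xi=\la a,\xi\ra b+\la b,\xi\ra a$. For $a\neq0$ put
\[R(a)=\{z\in V_k\cap a^\perp\mid a\cdot z\in\mathcal N_V\}.\]
For $z,z'\in a^\perp$ we have $[a\cdot z,a\cdot z']=\la z,z'\ra\,a\cdot a$. So $R(a)$ is a vector space over $\Q$, and it has the following two properties.
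\begin{enumerate}
\item[(a)] If $z,z'\in R(a)$, then $\la z,z'\ra a\in R(a)$.
\item[(b)] If $N=t\,b\cdot b\in\mathcal N_V$ with $t\in k$ and $b\in a^\perp$, then $N(R(a))\subset R(a)$.
\end{enumerate}
Property (b) holds since $1+nN\in\Gamma$ fixes $a$ for some $n\geq1$.

\begin{lemma}\label{edge}
Let $e$ and $\tau$ be as in Lemma \ref{transverse}. There are $b,b'\in k-\{0\}$ such that for all $t\in\Q(\tau)$ we have $bt\,w_e\in R(v)$ and $b't\,w_e\cdot w_e\in\mathcal N_V$.
\end{lemma}
\begin{proof}
Write $w=w_e$ and apply Proposition \ref{unipotent} with $K_0=K'\cap K$. The operator induced by $X$ on $V$ is a combination of $v\cdot v$, $v\cdot w$ and $w\cdot w$. It maps $W$ onto $\R w$. So it equals $w\cdot z$, where $z\in bv+kw$ and $b\neq0$. Thus $z\in R(w)$.

The vectors $v$ and $u=p(\sigma)$ lie in $W\subset w^\perp$, and $\la u,v\ra\neq0$. By (b), the space $R(w)$ is invariant under $N_{\sigma_D}$ and $N_\sigma$. Hence it contains $(N_{\sigma_D}N_\sigma)^jz=b(-\tau)^jv$ for all $j\geq1$, and so it contains $b\,\Q(\tau)v$. This is the first assertion. Applying $N_\sigma$ once more shows that $R(w)$ contains a nonzero multiple of $u$. The second assertion now follows from (a).
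\end{proof}

\begin{proposition}\label{heisenberg}
$R(v)=V_k\cap v^\perp$.
\end{proposition}
\begin{proof}
Fix an essential edge $e_0$ and put $F=\{t\in k\mid tw_{e_0}\in R(v)\}$. By Lemma \ref{edge}, this is a nonzero vector space over $\Q$. Let $k'$ be the field of all $t\in k$ with $tF\subset F$.

Let $\rho$ be an embedding of $k$ other than the identity. It does not fix all the $c_i$, since otherwise $v$ would lie in the intersection of $V$ with its conjugate under $\rho$. As $S$ is connected, there is a horizontal saddle connection $s$ whose adjacent cylinders satisfy $\rho(c_i/c_{i'})\neq c_i/c_{i'}$. Choose a vertex of $\Delta$ at which $s$ has positive length, and an essential edge $e$ at this vertex with $\la w_e,w_{e_0}\ra\neq0$. Lemma \ref{transverse}, applied to $e$ and $s$, yields a number $\tau$ which is not fixed by $\rho$.

Apply (b) to $Fw_{e_0}\subset R(v)$, first with the operators $b't\,w_e\cdot w_e$ for $t\in\Q(\tau)$, and then with a nonzero multiple of $w_{e_0}\cdot w_{e_0}$. We find a number $b''\in k-\{0\}$ such that $b''\,\Q(\tau)F\subset F$. Comparing dimensions over $\Q$ gives $\Q(\tau)F=F$, and so $\tau\in k'$. Thus no embedding of $k$ other than the identity fixes $k'$ pointwise. Therefore $k'=k$ and $F=k$.

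We have shown that $kw_e\subset R(v)$ for every essential edge $e$. These lines span $v^\perp/v$, and (a) gives $kv\subset R(v)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{monodromy}]
Assume first that $r\geq2$. By irreducibility there is a translate $v'$ of $v$ under $\Gamma$ with $\la v,v'\ra\neq0$, and $R(v')=V_k\cap(v')^\perp$ as well. Extend $v$ and a multiple of $v'$ to a symplectic basis of $V_k$. If $a,b$ are orthogonal to $v$, to $v'$ and to each other, then $v\cdot a$ and $v'\cdot b$ generate a Lie algebra of nilpotent endomorphisms, and
\[[v\cdot a,\,v'\cdot b]=\la v,v'\ra\,a\cdot b.\]
Hence $\mathcal N_V$ contains all root spaces of $\mathfrak{sp}(2r,k)$. So for some $n\geq1$, the group $\Gamma$ contains the root elements with parameters in $n\mathcal O$. For $r\geq2$, these elements generate a subgroup of finite index in $\Sp(2r,\mathcal O)$ \cite{BMS67,T76}. This is the first part of the theorem.

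Now let $r$ be arbitrary. The span of $\Gamma$ over $\Q$ is $\operatorname{End}_k(V_k)$. For $r\geq2$ this follows from the first part. For $r=1$, the span contains the scalars $\psi+\psi^{-1}$ and hence the trace field $k$, and Burnside's theorem applies. So the translations span $\Hom_k(V_k,K_{1,k})$ for a subspace $K_1\subset K$ defined over $k$. Assume that $K_1\neq K$.

If $r=1$, apply Proposition \ref{unipotent} with $T'=T$ and with a hyperplane $K_0\supset K_1$ of $K'=K$. Then $1+nX$ is a translation for some $n\geq1$, and the image of $X$ is not contained in $K_1$. This is a contradiction.

If $r\geq2$, note that the action of $\hat\Gamma$ on $T/K_1$ factors through $\Gamma$. We have $H^1(\Gamma,V)=0$, as $\Gamma$ is an irreducible lattice of higher rank (Chapter IX, Theorem 6.15 of \cite{Ma91}). So the trivial submodule $K/K_1$ has an invariant complement. Its preimage is a proper invariant subspace of $T$ which is not contained in $K$, again a contradiction.
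\end{proof}

\section{The image of the period map}\label{sec:image}

In this section we deduce Theorem \ref{haupt}. Call a plane in $T$ \emph{symplectic} if $\la\,,\ra$ does not vanish on it. Whether a class $x+iy$ of positive area is realized only depends on the symplectic plane spanned by $x$ and $y$, so we may speak of realized planes. They form a nonempty open $\hat\Gamma$-invariant set. The real algebraic group
\[\hat G=\Sp(V)\ltimes\Hom(V,K)\]
of all automorphisms of $T$ which preserve $\la\,,\ra$ and fix $K$ pointwise acts transitively on the symplectic planes.

\begin{lemma}\label{nonarith}
If $k\neq\Q$, then every symplectic plane is realized.
\end{lemma}
\begin{proof}
The subgroups $n\mathcal O$ are dense in $\R$. By Theorem \ref{monodromy}, the closure of $\hat\Gamma$ contains $\Hom(V,K)$, and for $r\geq2$ it equals $\hat G$. For $r=1$, the group $\Hom(V,K)$ is already transitive on the symplectic planes. In both cases, every $\hat\Gamma$-orbit is dense.
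\end{proof}

From now on assume that $k=\Q$. Then $\hat\Gamma$ is an arithmetic lattice in $\hat G$. This follows from Theorem \ref{monodromy}, together with the fact that for $r=1$, the manifold $\M$ contains a square-tiled surface, whose Veech group is a lattice.

Fix a decomposition $T=\Pi\oplus\Pi'\oplus K$, where $\Pi$ is a symplectic plane and $\Pi'$ is orthogonal to $\Pi$. The stabilizer of $\Pi$ is
\[H=(\SL(\Pi)\times\Sp(\Pi'))\ltimes\Hom(\Pi',K).\]
It is connected and generated by unipotent elements. The planes which are not realized define a proper closed $H$-invariant subset $\mathcal Z$ of $\hat\Gamma\backslash\hat G$.

\begin{lemma}\label{closure}
The closure of each $H$-orbit in $\mathcal Z$ has the form $\hat\Gamma gH_1$. Here $H_1$ is the stabilizer of $\Pi\oplus K_1$ for some $K_1\subset K$, and the subspace $g(\Pi\oplus K_1)$ is defined over $\Q$.
\end{lemma}
\begin{proof}
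By Ratner's theorem \cite{Ra91}, the closure is an orbit $\hat\Gamma gH_1$ of finite volume of a closed connected group $H_1\supset H$. As $\mathcal Z$ is proper, $H_1\neq\hat G$. As a module for $\SL(\Pi)\times\Sp(\Pi')$, the Lie algebra of $\hat G$ is the sum of the Lie algebra of $H$, of $\Hom(\Pi,K)$, and for $r\geq2$ of the irreducible module $\Pi\otimes\Pi'$. The last summand is not isomorphic to a submodule of $\Hom(\Pi,K)$, and together with $H$ it generates $\hat G$. Hence the Lie algebra of $H_1$ is obtained from that of $H$ by adding $\Hom(\Pi,K_1)$ for some $K_1\subset K$. So $H_1$ is the stabilizer of $\Pi\oplus K_1$.

Put $T_1=g(\Pi\oplus K_1)$ and $\Pi_1=p(T_1)$. All symplectic planes in $T_1$ fail to be realized. By Borel's density theorem, the group $H_2=gH_1g^{-1}$ is defined over $\Q$. The space $T_1$ is the smallest $H_2$-invariant subspace which projects onto $\Pi_1$. So if $\Pi_1$ is rational, then so is $T_1$.

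Assume that $\Pi_1$ is not rational. Its Galois conjugates are $H_2$-invariant planes. This forces $r=2$, and the conjugate of $\Pi_1$ is $\Pi_1^\perp$. The smallest invariant subspace which projects onto $\Pi_1^\perp$ contains $K$, and hence so does its conjugate $T_1$. Thus $T_1$ is the full preimage of $\Pi_1$ in $T$.

No proper rational subspace of $V$ contains $\Pi_1$. Therefore, for each proper rational subspace of $T$, the lifts of $\Pi_1$ which it contains form a proper affine subspace, possibly empty, of the space of all lifts. So some symplectic plane in $T_1$ lies in no proper rational subspace of $T$. By Proposition \ref{generic}, this plane is realized. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{haupt}]
The absolute periods of a class $x+iy$ of positive area form a lattice if and only if $p(x)$ and $p(y)$ span a rational plane. So the first part follows from the second. By Lemma \ref{nonarith}, we may assume that $k=\Q$. By Lemma \ref{closure}, it then suffices to show that only finitely many $H$-orbit closures in $\mathcal Z$ are maximal with respect to inclusion.

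We first check that all $H$-orbits meet a fixed compact set. The projection $\hat\Gamma\backslash\hat G\to\Gamma\backslash\Sp(V)$ is proper. By a theorem of Dani and Margulis \cite{DM91}, there is a compact subset of $\Gamma\backslash\Sp(V)$ which meets every unipotent orbit $\Gamma gU$ for which $gUg^{-1}$ lies in no proper parabolic subgroup defined over $\Q$. The image of $H$ preserves no nonzero isotropic subspace of $V$, so it lies in no proper parabolic subgroup. Its nilpotent cone is irreducible and spans its Lie algebra. Hence for each $g$ it contains a one-parameter unipotent group $U$ which avoids the countably many subgroups in question.

Assume now that $\mathcal Z_1,\mathcal Z_2,\dots$ are pairwise distinct maximal orbit closures. They are orbits of finite volume of groups generated by unipotent elements, and they meet a fixed compact set. By the theorem of Mozes and Shah \cite{MS95}, along a subsequence their invariant probability measures converge to the invariant measure on a closed orbit $\mathcal Z_\infty$ of a connected group $H_1$. Moreover, $\mathcal Z_n\subset\mathcal Z_\infty g_n$ for some $g_n\to1$.

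The set $\mathcal Z_\infty$ is $H$-invariant and contained in $\mathcal Z$. As in Lemma \ref{closure}, the group $H_1$ is the stabilizer of a subspace $\Pi\oplus K_1$. Since $\mathcal Z_\infty g_n$ contains an $H$-orbit, the subspace $g_n^{-1}(\Pi\oplus K_1)$ is $H$-invariant. It is close to $\Pi\oplus K_1$ and meets $K$ in $K_1$, so for large $n$ the two subspaces coincide. Thus $g_n\in H_1$ and $\mathcal Z_n\subset\mathcal Z_\infty$.

Finally, $\mathcal Z_\infty$ is itself an $H$-orbit closure. Indeed, the normal closure of $H$ in $H_1$ is $H_1$, so $H$ acts ergodically on $\mathcal Z_\infty$ by the Mautner phenomenon. By maximality, $\mathcal Z_n=\mathcal Z_\infty$ for all large $n$. This contradiction completes the proof.
\end{proof}

\end{document}
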